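\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fM}{\mathfrak M}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\title{On the K-moduli Space of Quartic Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In 1992, Ding and Tian~\cite{DT} showed that the Futaki invariants of
the singular degenerations of a Fano manifold obstruct K\"ahler--Einstein
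metrics. The resulting theory of K-stability now provides projective
moduli spaces of K-polystable Fano varieties~\cite{LXZ,Xu}. It does not
tell us what these spaces are in a given case.

Xu and Zhuang~\cite[Problem 7]{XZ} ask for a description of the K-moduli
space of $n$-dimensional hypersurfaces of degree $d$. For cubics it is the
GIT quotient. This was proved for $n=3,4$ in~\cite{LX,Liu}, and in all
dimensions in 2026 (see~\cite{SS} together with~\cite{ODP}, and the works
of Kong--Shen--Zhao--Zhao and Pan--Wu discussed in~\cite{KLHX}). For
quartics the GIT quotient is the wrong answer, since it contains the double
quadric. Abban, Cheltsov, Kasprzyk, Liu and Petracci~\cite{ACKLP} found
K-polystable limits of quartic threefolds which are weighted complete
intersections of type $(2,2,4)$. K.~Liu and H.~Xu~\cite{KLHX} recently
proved that smooth Fano quartics are K-stable. As far as we know, the
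K-moduli space has not been determined for any $d\ge4$ in any dimension.

In this paper we determine it for $d=4$ and all $n\ge 32$. The answer is
computed by the method of Lu~\cite{Lu}, who expressed the Futaki invariant
of a complete intersection through the eigenvalues of the vector field on
the defining equations.

Let $\fM$ be the closure, in the moduli stack of K-semistable Fano
varieties, of the locus of smooth quartics in $\PP^{n+1}$, and let $M$ be
its good moduli space. Put
\begin{equation}\label{const}
\gamma=\frac{2(n+1)}{3(n+2)},\qquad
\nu=2-2\gamma=\frac{2(n+4)}{3(n+2)},\qquad
q_0=x_0^2+\cdots+x_{n+1}^2 .
\end{equation}
For $m$ divisible by $3(n+2)$, let $A_m$ be the space of
$SL_{n+2}$-invariant polynomials of degree $m$ on the space of quartic
forms which have multiplicity at least $\gamma m$ at the point $q_0^2$.

Let $y_1,y_2$ be variables of degree two, and let $\cP$ be the vector space
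of triples $p=(Q_1,Q_2,G)$ of forms of degrees $2,2,4$ in $\C[x,y_1,y_2]$.
The regular sequences form an open set $\cP^\circ$, and $p\in\cP^\circ$
defines a complete intersection $X_p\subset\PP(1^{n+2},2^2)$. Put
$\Delta(p)=\det(\partial Q_i/\partial y_j)$. If $\Delta(p)\neq0$, we can
solve $Q_1=Q_2=0$ for $y_1,y_2$. Substituting in $G$ gives a quartic form
$F_p(x)$, and $X_p\cong\{F_p=0\}$. Our main theorem is the following.

\begin{theorem}\label{main}
Let $n\ge32$.
\begin{enumerate}
\item Every variety in $\fM$ is isomorphic to some $X_p$, and $\fM$ is a
smooth connected component of the K-moduli stack.
\item $M\cong\Proj\bigoplus_m A_m$.
\item For $I\in A_m$, the function $\tilde I(p)=\Delta(p)^{\nu m}I(F_p)$ is
a polynomial on $\cP$. For $p\in\cP^\circ$, the scheme $X_p$ is a
K-semistable Fano variety if and only if $\tilde I(p)\ne0$ for some $m>0$
and some $I\in A_m$.
\end{enumerate}
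\end{theorem}

\begin{cor}\label{maincor}
Let $n\ge 32$ and let $F\ne0$ be an arbitrary quartic form in $n+2$
variables. The hypersurface $\{F=0\}$ is K-semistable if and only if
$I(F)\neq0$ for some invariant $I$ of degree $m>0$ whose multiplicity at
the double quadric $q_0^2$ is at least $\frac{2(n+1)}{3(n+2)}\,m$.
\end{cor}

The closest earlier work is~\cite{KLHX}. There the limiting hyperplane
system is studied, and its possible images are classified, in order to show
that a smooth quartic is its own K-polystable replacement. Sections~4
and~5 overlap with that step. We take from its chapter on cubics the use of
slope semistability, the volume estimate in the case $j=1$ of
Lemma~\ref{regular}, and the device of finding a relation $\ell z=G'$ by
counting dimensions. We prove what we need here, and use no theorem
of~\cite{KLHX} or~\cite{ODP}. Parts (2) and (3) of Theorem~\ref{main} and
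the corollary appear to be new in every dimension. The cases $3\le n\le31$
and $d\ge5$ of the problem are not settled here.

\section{Preliminaries}

We work over $\C$, and Fano varieties are klt. Throughout, $n\ge32$ and
\[
r=n-2,\qquad \rho=\frac{n-2}{n+1}.
\]
We use the following results. A general reference is~\cite{Xu}.

\begin{enumerate}
\item[(K1)] K-semistability is open in $\Q$-Gorenstein families. We have
$\fM=[\mathcal H/PGL]$, where $\mathcal H$ is locally closed in a Hilbert
scheme of pluri-anticanonically embedded varieties. The closed points of
$\fM$ are K-polystable, the map $\mathcal H\to M$ is affine, $M$ is
projective, and a power of the CM line bundle descends to an ample line
bundle on $M$.

\item[(K2)] Let $X$ be K-semistable of dimension $n$, with
$-K_X\sim_\Q rL$. Every divisorial valuation $v$ satisfies
$A_X(v)\ge rS(v)$, where $A_X$ is the log discrepancy and
\[
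S(v)=\frac1{L^n}\int_0^\infty\vol(L-tv)\,dt .
\]
This inequality characterizes K-semistability, also for pairs, and it is
linear in the boundary. Consider boundaries on a variety $Y$, proportional
to $-K_Y$, each of which gives a K-semistable log Fano pair or a log
canonical Calabi--Yau pair. Then any log Fano convex combination of them is
K-semistable.

\item[(K3)] K-semistability passes in both directions along crepant finite
Galois covers of log Fano pairs~\cite{LZ,Zh}.

\item[(K4)] If $X$ is K-semistable and $-K_X\sim_\Q\iota N$ for an integral
Weil divisor $N$, then $\iota(-K_X)^n\le(n+1)^{n+1}$. Indeed, the left side
is the normalized volume of the cone $\Spec\bigoplus_m H^0(mN)$
by~\cite{LiX}, and this is at most $(n+1)^{n+1}$ by~\cite{LX}.

\item[(K5)] A K-polystable Fano variety $X$ has a K\"ahler--Einstein
metric~\cite{LXZ}. Hence $\Omega_X^{[1]}$ and the extension
$0\to\Omega^{[1]}_X\to\mathcal E\to\OO_X\to0$ with class $c_1(X)$ are slope
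semistable with respect to $-K_X$~\cite{DGP}.
\end{enumerate}

Let $\cP^K\subset\cP^\circ$ be the set of $p$ for which $X_p$ is a
K-semistable Fano variety. The sheaves $\OO_{X_p}(m)$ are Cohen--Macaulay
and flat over $\cP^\circ$, and $\omega_{X_p}=\OO_{X_p}(-r)$. So $\cP^K$ is
open and maps to the K-moduli stack.

\begin{lemma}\label{smooth}
The map from $\cP^K$ to the K-moduli stack is smooth.
\end{lemma}

{\bf Proof:} Let $R=\C[x,y]/(Q_1,Q_2,G)$ and $U=X_p\setminus\{x=0\}$. The
ideal $(x)$ has depth at least $n-1$ on $R$. Hence
$R=\bigoplus_m H^0(U,\OO(m))$, and $H^i(U,\OO(m))=0$ for $i=1,2$ and all
$m$. On any deformation of $X_p$ over an Artin ring, the line bundle
$\OO_U(1)$ therefore lifts uniquely, and its section ring is a flat
deformation of $R$. The $\Proj$ of this ring is the given deformation,
because the two agree over $U$. Generators and equations of $R$ lift along
each small extension of the base, which gives formal smoothness.
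\qed

\begin{lemma}\label{hilb}
Every $X$ in $\fM$ carries a Weil divisor $L$ with $-K_X\sim_\Q rL$ such
that $R=\bigoplus_{m\ge0}H^0(X,mL)$ has Hilbert series
\begin{equation}\label{series}
h(t)=\frac{1-t^4}{(1-t)^{n+2}} .
\end{equation}
\end{lemma}

{\bf Proof:} We argue as in~\cite{Liu}. Let $X$ be the special fibre of a
$\Q$-Gorenstein family $\mathcal X$ of smooth quartics over a smooth curve
germ. After a base change, the hyperplane class extends to a Weil divisor
$\mathcal L$ with $-K_{\mathcal X}\sim r\mathcal L$. Since $\mathcal X$ is
klt, $\OO(m\mathcal L)$ is Cohen--Macaulay~\cite[5.25]{KM}, so it restricts
to $\OO_X(mL)$ with $L=\mathcal L|_X$. For $m\ge0$ its higher cohomology on
the fibres is zero by Kawamata--Viehweg vanishing. The lemma follows by
flatness.
\qed

\section{The Futaki Invariant of a Weighted Complete Intersection}

For a test configuration of a graded ring $R$, let $h_m=\dim R_m$ and let
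$w(m)$ be the total weight in degree $m$ on the central fibre. We normalize
the Futaki invariant by
\[
\frac{w(m)}{mh_m}=\mathrm{const}-\frac{\Fut}{2m}+O(m^{-2}).
\]
The weights are those of the associated decreasing filtration of $R$, so
K-semistability implies $\Fut\ge0$.

Let $R=\C[z_0,\dots,z_N]/(F_1,\dots,F_s)$ be a complete intersection with
Hilbert series~\eqref{series}, where $\deg z_j=a_j$ and $\deg F_i=d_i$.
Give $z_j$ an integer weight $w_j$. Let $F_i^0$ be the part of $F_i$ of
lowest weight, and let $\kappa_i$ be that weight. Thus $\kappa_i$ is the
eigenvalue of the vector field $\sum w_jz_j\,\partial/\partial z_j$ on
$F_i^0$.

\begin{prop}\label{futaki}
If $F^0_1,\dots,F_s^0$ is a regular sequence, then the equations
$t^{-\kappa_i}F_i(t^{w_0}z_0,\dots,t^{w_N}z_N)$ define a test configuration
with
\begin{equation}\label{lu}
\Fut=\sum_j w_j\Big(1-\frac\rho{a_j}\Big)
-\sum_i\kappa_i\Big(1-\frac\rho{d_i}\Big).
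\end{equation}
\end{prop}

When all $a_j=1$ and $\sum w_j=0$, this is the formula of~\cite{Lu} up to a
positive factor. We derive the weighted form from the equivariant Hilbert
series, as in~\cite{CS}.

{\bf Proof:} Every fibre is a complete intersection, so the family is flat.
The Koszul complex gives
\[
\sum_m w(m)t^m=h(t)\Big(\sum_j\frac{w_jt^{a_j}}{1-t^{a_j}}
-\sum_i\frac{\kappa_it^{d_i}}{1-t^{d_i}}\Big).
\]
The poles other than $t=1$ are simple, and contribute bounded terms to
$w(m)$. Put $\tau=\sum w_j-\sum\kappa_i$ and
$\theta=\sum w_j/a_j-\sum\kappa_i/d_i$. For $t=e^{-u}$, the bracket is
$\theta/u-\tau/2+O(u)$, and $h(t)=4u^{-n-1}(1+ru/2+O(u^2))$. Therefore
\begin{align*}
h_m&=\frac4{n!}\Big(m^n+\frac{rn}2m^{n-1}+\cdots\Big),\\
w(m)&=\frac4{n!}\Big(\frac{\theta}{n+1}m^{n+1}
+\frac{r\theta-\tau}2m^n+\cdots\Big).
\end{align*}
Dividing, we get $\Fut=\tau-\rho\theta$.
\qed

\section{Linear Forms on a Limit of Quartics}

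In this section and the next, $X$ is a K-polystable member of $\fM$, and
$L$ and $R$ are as in Lemma~\ref{hilb}. The elements of $R_1$ are called
linear forms. We fix a basis $x_0,\dots,x_{n+1}$ of $R_1$. For a Weil
divisor $D$ put $\deg D=(L^{n-1}\cdot D)/L^n$. A rational map from $X$ to a
projective variety is regular in codimension one, so $\Q$-Cartier divisors
pull back to Weil $\Q$-divisors on $X$.

\begin{lemma}\label{slope}
Let $\psi:X\dashrightarrow Y$ be a dominant map to a projective variety of
dimension $k\ge1$, and let $\eta\neq0$ be a rational $k$-form on $Y$. Then
$\deg\dv(\psi^*\eta)\le-kr/n$. If $\psi^*H\sim L$ for a Cartier divisor $H$
on $Y$, then
\begin{equation}\label{slope2}
\deg\dv(\psi^*\eta)\le-(k+1)\rho .
\end{equation}
\end{lemma}

{\bf Proof:} The saturation of $\psi^*\Omega_Y$ in $\Omega_X^{[1]}$ has
rank $k$ and determinant $\OO(\dv\psi^*\eta)$, and $\Omega_X^{[1]}$ has
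slope $-r/n$. This gives the first inequality by (K5). The sheaf
$\mathcal E$ is isomorphic to the Atiyah extension of $L$ and has slope
$-\rho$. The Atiyah extension of $H$ pulls back to a subsheaf of
$\mathcal E$ of rank $k+1$ which maps onto $\OO_X$ in codimension one. Its
saturation again has determinant $\OO(\dv\psi^*\eta)$.
\qed

\begin{lemma}\label{support}
If $\Gamma\sim_\Q L$ is an effective $\Q$-divisor, then
$\deg\Gamma_{\mathrm{red}}>\rho$.
\end{lemma}

{\bf Proof:} If a prime divisor $D$ has coefficient $c>0$ in $\Gamma$, then
$\vol(L-tD)\ge(1-t/c)^nL^n$ for $t\le c$, so $S(D)\ge c/(n+1)$. By (K2),
$c\le1/\rho$. Thus $\Gamma_{\mathrm{red}}\ge\rho\Gamma$. If equality held,
$N=L-\Gamma_{\mathrm{red}}$ would be an integral divisor with
$-K_X\sim_\Q\frac{r(n+1)}3N$. Since $L^n=4$, (K4) would give
$4r/3\le(1+3/r)^n<25$. This is false for $r\ge30$.
\qed

\begin{lemma}\label{regular}
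For $j=1,2$, the common zero set of $j+1$ independent linear forms has no
component of codimension at most $j$ in $X$.
\end{lemma}

{\bf Proof:} Let $\pi:\tilde X\to X$ be a log resolution of the linear
system spanned by the forms. Write $\pi^*L\sim_\Q N+E$, where $N$ is the
pullback of a hyperplane by $\tilde X\to\PP^j$ and $E\ge0$ is the fixed
part. Put $\mu_i=((\pi^*L)^{n-i}\cdot N^i)/L^n$.

Suppose that there is a component of codimension $j$. Transversally to its
general point, $X$ is a smooth curve or a quotient surface singularity.
Passing to the smooth cover, we see that the linear system has log
canonical threshold at most $j$. So there is a divisorial valuation $v$
with $v(E)=1$ and $A_X(v)\le j$. For $0\le t\le1$,
\[
\vol(L-tv)\ge\big((1-t)\pi^*L+tN\big)^n .
\]
Integrating and using (K2), we get
\begin{equation}\label{mu}
1+\mu_1+\cdots+\mu_j\le(n+1)S(v)\le j+\frac{3j}r .
\end{equation}

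Let $j=1$. Lemma~\ref{slope} for the map to $\PP^1$ gives $2\mu_1\ge r/n$.
Then \eqref{mu} gives $r^2\le6n$, which is false.

Let $j=2$. By the first case there is no fixed divisor on $X$, so
$\mu_1=1$ and $\mu_2\le6/r$. The map to $\PP^2$ is dominant, since otherwise
its general fibre would be a divisor on which two independent linear forms
vanish. Let $\Phi\subset\tilde X$ be a component of a general fibre. It is
smooth of codimension two with trivial normal bundle, and
$A_X(\ord_\Phi)=2$. Vanishing to order $i$ along $\Phi$ imposes at most
$\binom{i+1}2h^0(\Phi,m\pi^*L)$ conditions on sections of $m\pi^*L$. Hence
\[
\vol(L-t\ord_\Phi)\ge\Big(1-\binom n2\mu_2t^2\Big)L^n .
\]
By (K2), $\frac23\big(\binom n2\mu_2\big)^{-1/2}\le S(\ord_\Phi)\le 2/r$.
Therefore
\[
\frac{2r^2}{9n(n-1)}\le\mu_2\le\frac6r ,
\]
that is, $(n-2)^3\le27n(n-1)$. This fails for $n\ge32$.
\qed

\begin{lemma}\label{rank}
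A nonzero quadratic form $q(x)$ which is zero in $R$ has rank at least
$12$.
\end{lemma}

{\bf Proof:} If $q$ has rank $b$, it is a polynomial in $b$ independent
linear forms. They map $X$ onto a nondegenerate subvariety of $\PP^{b-1}$,
of degree at least two and dimension $k$, where $1\le k\le b-2$. Let $Y$ be
a resolution of it and $H$ the hyperplane class. By Lemma~\ref{regular},
$H$ pulls back to $L$. A general curve section $C$ of $Y$ has
$h^0(K_C+H)=g(C)-1+H^k>0$. By Kawamata--Viehweg vanishing these sections
lift, one dimension at a time, to $K_Y+kH$. Now \eqref{slope2} gives
$k\ge(k+1)\rho$, that is, $k+1\ge(n+1)/3\ge11$.
\qed

\section{The Equations of the Limit}

Let $Z\subset\PP^{n+1}$ be the closure of the image of $X$ under $|L|$, and
let $k=\dim Z$. Suppose for the moment that $k<n$. By a \emph{model} we
mean a terminal $\Q$-factorial projective variety $Y$, whose function field
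is the algebraic closure of $\C(Z)$ in $\C(X)$, together with a nef and big
Cartier divisor $H$ such that the map $\psi:X\dashrightarrow Y$ satisfies
\[
\psi^*H\sim L,\qquad \psi^*H^0(Y,H)=R_1 .
\]
A resolution of the normalization of $Z$ in this field is a model, by
Lemma~\ref{regular}.

\begin{lemma}\label{adjoint}
Let $k<n$ and let $(Y,H)$ be a model. Then $K_Y+(k-2)H$ is not
pseudoeffective. If $\eta$ is a nonzero section of $K_Y+(k-1)H$, then the
zero divisor $B$ of $\psi^*\eta$ does not contain the support of any
effective $\Q$-divisor $\Gamma\sim_\Q L$.
\end{lemma}

{\bf Proof:} Since $Y$ is terminal, regular top forms on $Y$ pull back to
regular forms in codimension one on $X$. So \eqref{slope2} gives
\[
\deg\psi^*(K_Y+(k-2)H)\le k-2-(k+1)\rho=\frac{3(k+1)}{n+1}-3\le\rho-1<0 .
\]
This proves the first assertion. In the same way
$\deg B\le k-1-(k+1)\rho\le\rho$, and Lemma~\ref{support} gives the second.
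\qed

We use two classification results. The first is due to
Fujita~\cite{Fu1,Fu2}. Let $H$ be an ample Cartier divisor on a variety of
dimension $f$. If $h^0(H)=f+H^f$, then $H$ embeds it as a variety of
minimal degree: a projective space, a quadric, a rational normal scroll, or
a cone over the Veronese surface. If the variety is terminal with
$-K\sim(f-1)H$ and $H^f\ge3$, then $H$ is very ample and the general curve
sections are elliptic normal curves; for $H^f=4$ it is a complete
intersection of two quadrics.

The second is due to Andreatta and Tasin~\cite{AT}. Let $Y$ be terminal and
$\Q$-factorial of dimension $k\ge3$. A birational extremal contraction of
$Y$ on which $H$ is relatively ample and Cartier, and $K_Y+(k-2)H$ is
negative, is the weighted blow-up of a smooth point with weights
$(1,1,b,\dots,b)$.

\begin{prop}\label{image}
If $k<n$, then $Z$ is a complete intersection of two quadrics and
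$(Z,\OO_Z(1))$ is a model.
\end{prop}

{\bf Proof:} We have $k\ge3$, by Lemma~\ref{regular} applied to a general
fibre of $X\dashrightarrow Z$. Start with a smooth model on which $H$ is
base point free, and run a $(K_Y+(k-2)H)$-minimal model program. It ends
with a Mori fibre space by Lemma~\ref{adjoint} and~\cite{BCHM}.

We claim that each step takes a model to a model. Since $H$ is nef, the
step is $K_Y$-negative, so the singularities stay terminal. If $H$ is
trivial on the ray, then it is pulled back from a Cartier divisor on the
target of the contraction, and the claim is clear. Otherwise the step is a
weighted blow-up $\sigma:Y\to Y'$ as above, with exceptional divisor
$E=\PP(1,1,b,\dots,b)$. The divisor $H'=\sigma_*H$ is Cartier, and
$H=\sigma^*H'-cE$ with $c$ a positive multiple of $b$. The discrepancy of
$E$ is $(k-2)b+1$, so $c=b$. Thus $H$ makes $E$ a cone over a rational
normal curve, swept out by linear spaces $\PP^{k-2}$. At least
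$n+3-k\ge4$ independent sections of $H$ vanish on each of them. If $\psi$
mapped a prime divisor $D\subset X$ into $E$, the preimage in $D$ of one of
these linear spaces would have codimension at most two in $X$, contrary to
Lemma~\ref{regular}. So $\psi^*E=0$ and $\psi^*H'\sim L$. The divisor $H'$
is nef and big, and $H^0(H)\subset H^0(H')\subset R_1$. This proves the
claim.

We may therefore assume that $Y$ is a Mori fibre space. Its general fibre
$Y_0$ is terminal, of dimension $f$ say, and $-K_{Y_0}\equiv\tau H$ with
$\tau>k-2$. By vanishing, the polynomial $\chi(t)=\chi(Y_0,tH)$ satisfies
\[
\chi(-1)=\cdots=\chi(-(k-2))=0,\qquad\chi(0)=1,\qquad\chi(1)=h^0(Y_0,H).
\]
In particular $f\ge k-2$. Lemma~\ref{regular} shows that, for $j=1,2$,
\begin{itemize}
\item[$(*)$] no subvariety of codimension $j$ through a general point of
$Y$ lies in the zero set of $j+1$ independent sections of $H$.
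\end{itemize}

If $f=k-2$, then $\chi(1)=k-1$. So at least four independent sections vanish
on $Y_0$, contrary to $(*)$.

Suppose that $f=k-1$, or that $f=k$ and $\chi(1-k)=0$. Then $\chi$ vanishes
at $-1,\dots,1-f$, which gives $\chi(1)=f+(H^f\cdot Y_0)$. So $Y_0$ is a
variety of minimal degree. Through its general point passes a divisor of
degree at most two, which imposes at most $f+1$ conditions on sections of
$H$. For $f=k-1$ this leaves at least $n+2-k\ge3$ sections, and for $f=k$
at least $n+1-k\ge2$. Both contradict $(*)$.

Hence $Y=Y_0$ and $\chi(1-k)\ne0$. By duality there is a nonzero section
$\eta$ of $K_Y+(k-1)H$. Its divisor is $\Q$-linearly equivalent to
$(k-1-\tau)H$, so it is zero by Lemma~\ref{adjoint}. Thus
$-K_Y\sim(k-1)H$. Put $e=H^k$. Duality now gives $\chi(1)=k+e-1$, so
$e=n+3-k\ge4$. Therefore $H$ is very ample and $Y\cong Z$.

Suppose that $e\ge5$, and project $Z$ from $e-5$ general points of $Z$. The
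image $Z'\subset\PP^{k+3}$ has dimension $k$, and its general curve section
is an elliptic normal quintic. Hence $Z'$ is arithmetically Gorenstein of
codimension three, with the same Betti numbers as this curve. By~\cite{BE}
its ideal is generated by the Pfaffians of a skew $5\times5$ matrix of
linear forms. These quadrics have rank at most six, contrary to
Lemma~\ref{rank}. So $e=4$.
\qed

\begin{theorem}\label{ci}
The ring $R$ is a complete intersection of type $(2^a,4)$ in a polynomial
ring with $n+2$ variables of degree one and $a\le2$ variables of degree
two. In particular, $X\cong X_p$ for some $p\in\cP^K$.
\end{theorem}

{\bf Proof:} By Proposition~\ref{image}, $Z$ is a hypersurface or a
complete intersection of two quadrics. So the quadrics containing $Z$ have
a basis $q_1,\dots,q_a$ with $a\le2$. Since
$\dim R_2=\dim\C[x]_2$, we can add $a$ variables of degree two and obtain a
homomorphism
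\[
\phi:P=\C[x,y_1,\dots,y_a]/(q_1,\dots,q_a)\longrightarrow R
\]
which is bijective in degrees at most two. The Hilbert series of $P$ is
$(1-t)^{-n-2}$.

The rings $\C[x]/(q_1,\dots,q_a)$, $P$ and $P/\ell P$ are factorial, for
every linear form $\ell\ne0$. Indeed, by Lemma~\ref{rank} each nonzero
combination of the $q_i$ has rank at least ten modulo $\ell$. A singular
point lies in the kernel of such a combination. So these graded complete
intersections are regular in codimension three, and
\cite[XI, 3.14]{SGA} applies.

We claim that $\phi(P)$ has dimension $n+1$. This is clear if $k=n$.
Otherwise $T=\C[x]/(q_1,q_2)$ is the coordinate ring of $Z$. Suppose that
$y=\phi(y_1)$ is algebraic over $T$. Since $\C(Z)$ is algebraically closed
in $\C(X)$, we have $y=g/g'$ with coprime homogeneous $g,g'\in T$, and
$\deg g'>0$ because $y\notin T$. Every component of the divisor of $g'$ on
$X$ maps into $\{g=g'=0\}$, which has codimension two in $Z$. As $Z$ is
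terminal, the pullback of a generator of $\omega_Z(k-1)$ vanishes on all
these components. This contradicts Lemma~\ref{adjoint} and proves the
claim.

Thus $\ker\phi$ is generated by a prime element $G$. Comparison with
\eqref{series} shows that $\deg G$ is $3$ or $4$, and that $R=P/(G)$ if
$\deg G=4$.

Suppose that $\deg G=3$, and put $T'=P/(G)\subset R$. The Hilbert series of
$R/T'$ is $t^3(1-t)^{-n-1}$. Choose $z\in R_3\setminus T'$. Since
$\dim(R/T')_4=n+1$, there is a linear form $\ell\ne0$ with
$G'=\ell z\in T'$. Note that $G'\notin\ell T'$.

The cubic $G$ is nonzero and irreducible modulo $\ell$. Otherwise we could
write $G=\ell'q'-\ell q''$, with $\ell'$ linear and $\ell',q'\notin\ell P$.
Then $\ell'q'=\ell q''$ in $R$. The divisors of $\ell$ and $\ell'$ have no
common component by Lemma~\ref{regular}, so $q'\in\ell R_1$. This is
impossible because $P_2=R_2$.

Hence $T'/\ell T'$ is a domain, and $\ell,G'$ is a regular sequence in
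$T'$. It follows that the subring $T'[z]$ of $R$ is presented over $T'$ by
the single relation $\ell z-G'$. It then has Hilbert series \eqref{series},
so it equals $R$. Thus $R$ is the complete intersection with equations
\[
q_1,\dots,q_a,\quad G,\quad \ell z-G' .
\]
Take $\ell=x_0$. Give $x_0$ weight $1$, give $z$ weight $-1$, and give the
other variables weight $0$. The lowest parts of the equations are
$q_i|_{x_0=0}$, $G|_{x_0=0}$ and $x_0z-G'|_{x_0=0}$, all of weight zero.
They form a regular sequence, because $T'/\ell T'$ is a domain of dimension
$n$. By \eqref{lu},
\[
\Fut=(1-\rho)-\Big(1-\frac\rho3\Big)<0 .
\]
This contradicts the K-semistability of $X$. So $\deg G=4$. If $a<2$, we
add the missing variables $y_j$ and the equations $y_j=0$ to obtain $p$.
\qed

\section{The Computation of the CM Line Bundle}

\begin{lemma}\label{codim}
The K-semistable locus in the space of quartic forms has complement of
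codimension at least two. The same holds for $\cP^K$ in $\cP$.
\end{lemma}

{\bf Proof:} For $(\alpha,\beta)\in\C^2$ put
\[
f=\alpha(x_0^4+\cdots+x_3^4)+\beta x_0x_1x_2x_3,\qquad
F_{\alpha,\beta}=f+x_4^4+\cdots+x_{n+1}^4 .
\]
Let $(\alpha,\beta)\neq(0,0)$. The surface $\{f=0\}$ is smooth, nodal, or a
union of four planes, so $(\C^4,\{f=0\})$ is log canonical. Setting
$u_i=x_i^4$ for $i\ge4$ presents $\{F_{\alpha,\beta}=0\}$ as a crepant
Galois cover of $(Y,\frac34\sum H_i)$, where
$Y=\{f+\sum u_i=0\}\cong\PP(1^4,4^{n-3})$ and $H_i=\{u_i=0\}$. If any one
$H_i$ is omitted, this pair is a quotient of $\PP^n$, so it is K-semistable
by (K3). The pair $(Y,\sum H_i)$ is Calabi--Yau, and it is log canonical by
inversion of adjunction. By (K2) and (K3), $F_{\alpha,\beta}$ is
K-semistable.

A divisor of forms which are not K-semistable would be the zero set of a
homogeneous $SL_{n+2}$-invariant $J$ of positive degree. The polynomial
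$J(F_{\alpha,\beta})$ would have no zero except at the origin. It does
vanish there, since $F_{0,0}$ is GIT unstable. This is impossible, and the
first assertion follows.

The map $p\mapsto F_p$ is smooth on $\{\Delta\ne0\}$, and the divisor
$\{\Delta=0\}$ is irreducible. So it remains to find one point of $\cP^K$
with $\Delta=0$. Let $l_1,\dots,l_4$ be general linear forms in
$u_i=x_i^2$, $0\le i\le n+1$, and consider
\begin{equation}\label{pure}
l_1=l_2=y_1y_2-l_3l_4=0 .
\end{equation}
This is a crepant Galois cover of $(Y,\frac12\sum H_i)$, where now
$Y\subset\PP^{n+1}$ is the quadric $y_1y_2=l_3l_4$, and $H_i=\{u_i=0\}$.
Any $n$ of the $H_i$, with coefficient one, give a log canonical
Calabi--Yau pair, by inversion of adjunction on the cone. Any $n-2$ of
them, with coefficient $1/3$, give a toric log Fano pair with anticanonical
class $\frac23(n+1)H_i$. Each chosen $H_i$ has log discrepancy $2/3$, equal
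to its expected vanishing order for this class. So the Futaki invariant
vanishes in these $n-2$ directions of the torus. The other two directions
are reversed by $y_1\leftrightarrow y_2$ and $l_3\leftrightarrow l_4$. Thus
the toric pair has zero Futaki invariant and is K-semistable. Since
$\frac{n-2}3<\frac{n+2}2<n$, averaging over the choices and using (K2) and
(K3) shows that \eqref{pure} is K-semistable.
\qed

Let $\lambda$ be the CM line bundle for the polarization $\OO(2)$. It is
defined for the whole flat family over $\cP^\circ$ and for all quartics,
and it commutes with base change. In a test configuration, a section of
$\lambda$ which is constant over $t\ne0$ has order $c\Fut$ at $t=0$, where
$c>0$ depends only on the Hilbert polynomial~\cite{PT}.

On the projective space of quartics, $\lambda=\OO(e_0)$ for an integer
$e_0$. Let $\epsilon(F)$ be its tautological trivialization over the
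nonzero forms. It is $SL_{n+2}$-invariant, and
$\epsilon(tF)=t^{-e_0}\epsilon(F)$. Let $\epsilon_\cP$ be a trivialization
of $\lambda$ over $\cP^\circ$.

\begin{prop}\label{cm}
We have $e_0>0$ and, up to a constant factor,
\[
\epsilon(F_p)=\Delta(p)^{\nu e_0}\,\epsilon_\cP(p).
\]
\end{prop}

{\bf Proof:} Let $F$ be a monomial of weight $\kappa\ne0$, for weights with
$\sum w_j=0$. The constant section of the corresponding test configuration
is $\epsilon(t^\kappa F)=t^{-e_0\kappa}\epsilon(F)$. By \eqref{lu},
$e_0=c(1-\rho/4)$.

By Lemma~\ref{codim}, a unit on $\cP^\circ\cap\{\Delta\neq0\}$ is a
constant times a power of $\Delta$. So we may write
$\epsilon(F_p)=\Delta^{e_1}\epsilon_\cP$. The triples
$(q_0-ty_1,\,y_2,\,y_1^2)$ form a test configuration of the double quadric,
in which $y_1$ has weight one and the other variables have weight zero. By
\eqref{lu},
\[
\Fut=\Big(1-\frac\rho2\Big)-2\Big(1-\frac\rho4\Big)=-1 .
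\]
Here $F_p=t^{-2}q_0^2$ and $\Delta=-t$, so the constant section
$\epsilon(q_0^2)$ has order $e_1-2e_0$. Hence $e_1=2e_0-c=c(1-\rho/2)$, and
\[
\frac{e_1}{e_0}=\frac{1-\rho/2}{1-\rho/4}=\frac{2(n+4)}{3(n+2)}=\nu .
\]
\qed

\begin{lemma}\label{order}
Let $I$ be an invariant of degree $m$, with $3(n+2)\mid m$. Then
$\tilde I=\Delta^{\nu m}I(F_p)$ is regular along $\{\Delta=0\}$ if and only
if $I\in A_m$.
\end{lemma}

{\bf Proof:} Take a formal arc transversal to $\{\Delta=0\}$ at a general
point. By invertible changes of $y_1,y_2$ and of the equations over
$\C[[t]]$, including completion of the square, we bring it to the form
$(q_t-ty_1,\,y_2,\,y_1^2+g_t)$, where $q_t,g_t$ are forms in $x$ and the
quadric $q_t$ is nondegenerate at $t=0$. These changes multiply $\Delta$
and $F_p$ by units. So along the arc, up to a unit,
\[
\tilde I=t^{\nu m}I(t^{-2}q_t^2+g_t)=t^{-2\gamma m}I(q_t^2+t^2g_t).
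\]
All nondegenerate quadrics are equivalent to $q_0$. Hence this is regular
if $I\in A_m$. For the converse, use the arcs
$(q_0-ty_1,\,y_2,\,y_1^2+g)$ with $g$ general.
\qed

{\bf Proof of Theorem~\ref{main}:} By Lemmas~\ref{smooth} and~\ref{codim},
the image of $\cP^K$ is a nonempty, smooth, irreducible open substack of
the K-moduli stack. Its general point is a smooth quartic, so it lies in
$\fM$. By Theorem~\ref{ci} it contains every closed point of $\fM$, so it
equals $\fM$. This proves (1).

The quartic hypersurfaces form a dense open substack of $\fM$, the image of
$\cP^K\cap\{\Delta\ne0\}$. Isomorphisms between quartics are linear by the
Lefschetz theorem, so this substack is the quotient by $PGL_{n+2}$ of the
K-semistable locus in the projective space of quartics. Let $j>0$ be
sufficiently divisible and put $m=je_0$. By Lemma~\ref{codim}, the sections
of $\lambda^j$ over this substack are the $I\epsilon^j$, with $I$ an
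invariant of degree $m$. By Proposition~\ref{cm}, such a section pulls back
to $\tilde I\epsilon_\cP^j$. It extends to $\fM$ if and only if $\tilde I$
is regular on $\cP^K$. By Lemmas~\ref{codim} and~\ref{order}, this happens
exactly when $I\in A_m$, and then $\tilde I$ is a polynomial. Thus
\[
H^0(\fM,\lambda^j)=A_{je_0}.
\]
Now (K1) gives (2). It also shows that for each $p\in\cP^K$ some $\tilde I$
of positive degree is nonzero at $p$.

Conversely, let $p\in\cP^\circ$ and $\tilde I(p)\neq0$, with $I\in A_m$ and
$m>0$. A power of $I$ is a section of an ample line bundle on $M$, so its
nonvanishing locus $\mathcal H_I\subset\mathcal H$ is affine. Choose an
affine neighbourhood $U\subset\cP^\circ$ of $p$ on which $\tilde I\ne0$.
Let $\tilde U\to U$ be the bundle of projective frames of the
pluri-anticanonical system used in (K1), which we take sufficiently
divisible. It is smooth and affine, and it maps to the Hilbert scheme. The
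fibre product of $\tilde U$ and $\mathcal H_I$ over the Hilbert scheme is
closed in $\tilde U\times\mathcal H_I$, hence affine. On the other hand, it
is the open subset of $\tilde U$ lying over $U\cap\cP^K$, whose complement
has codimension at least two by Lemma~\ref{codim}. An affine open subset of
a smooth variety with such a complement is the whole variety. So
$p\in\cP^K$, and (3) is proved.
\qed

Corollary~\ref{maincor} is the case $p=(y_1,y_2,F)$ of (3), after replacing
$I$ by a power.

\section{Examples}

We keep the assumption $n\ge32$.

\begin{ex}
The discriminant satisfies the multiplicity condition of
Corollary~\ref{maincor}.
\end{ex}

Its degree is $m=(n+2)3^{n+1}$. For a general quartic $g$, the line joining
$g$ to $q_0^2$ meets the discriminant transversally away from $q_0^2$. A
singular point $x$ of $g+sq_0^2$ has $sq_0(x)\ne0$. After rescaling $x$, it
solves $\nabla g=\nabla q_0$, and it determines $s$. These cubic equations
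have no solution at infinity, so they have at most $3^{n+2}$ solutions.
The multiplicity at $q_0^2$ is therefore at least
\[
m-3^{n+2}=\frac{n-1}{n+2}\,m>\gamma m .
\]
Thus smooth quartics are K-semistable, in agreement with~\cite{KLHX}.

\begin{ex}
Let $g$ be a quartic form in the null cone of $SO(q_0)$. Then $q_0^2+g$ is
GIT semistable but not K-semistable.
\end{ex}

Indeed, the closure of its orbit contains the GIT semistable form $q_0^2$,
where every element of $A_m$ with $m>0$ vanishes. Formula \eqref{lu} shows
the instability directly. Write the equations as $q_0-y=y^2+g=0$. If $g$
has lowest weight $2\kappa>0$ for a one-parameter subgroup of $SO(q_0)$,
and $y$ is given weight $\kappa$, then $\Fut=-\kappa$.

\begin{ex}
The members of $\fM$ which are not quartic hypersurfaces form an
irreducible divisor.
\end{ex}

This divisor is the image of $\cP^K\cap\{\Delta=0\}$. Its general point is
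a double cover of a smooth quadric, branched along a quartic section. The
members whose section ring needs two generators of degree two are given by
$\partial Q_i/\partial y_j=0$ for all $i,j$. They form an irreducible
substack of codimension four, which is nonempty by \eqref{pure}. So both
variables $y_1,y_2$ are needed in Theorem~\ref{main}.

\end{document}
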